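\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\na{\nabla}
\def\ep{\varepsilon}
\def\vphi{\varphi}
\def\cM{\mathcal M}
\def\cL{\mathcal L}
\def\cB{\mathcal B}
\def\Dpq{\mathcal D^{p,q}(\R^n)}
\def\deGNS{\delta_{\rm GNS}}
\def\dGNS{d_{\rm GNS}}
\DeclareMathOperator{\Per}{Per}
\numberwithin{equation}{section}

\title{Sharp stability for the Gagliardo--Nirenberg--Sobolev inequality with arbitrary exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: 26D10, 46E35, 49Q22, 35J92.}
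\footnotetext{\emph{Key words and phrases}: Gagliardo--Nirenberg--Sobolev inequality, Nash inequality, stability estimates, mass transportation, ground states.}

\begin{abstract}
By transporting a density built from the ground state, we extend the mass transportation proof of the sharp Gagliardo--Nirenberg--Sobolev inequality to all $n\geq2$, $1<p<\infty$ and $1\leq q<r<p^*$, where the extremal functions are in general not explicit. We deduce that, in this whole range, the deficit is comparable to a squared distance from the set of extremal functions. This gives gradient stability with the optimal exponent $\max\{2,p\}$ for each of these inequalities, including the Nash inequality. The stability constants are constructive.
\end{abstract}

\section{Introduction}
Let $n\geq 2$ and $1<p<\infty$. Put $p^*=np/(n-p)$ if $p<n$, and $p^*=\infty$ otherwise. The Gagliardo--Nirenberg--Sobolev (GNS) inequality reads
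\begin{equation}\label{eq:GNS}
\|u\|_r\leq A\,\|\na u\|_p^\theta\,\|u\|_q^{1-\theta},\qquad u\in\Dpq,
\end{equation}
where
\begin{equation}\label{eq:range}
1\leq q<r<p^*,\qquad \frac1r=\theta\Big(\frac1p-\frac1n\Big)+\frac{1-\theta}q .
\end{equation}
Here $\Dpq$ is the space of real functions obtained by completing $C_0^\infty(\R^n)$ for the norm $\|\na u\|_p+\|u\|_q$, and $A$ always stands for the best constant. By symmetrization \cite{BZ} and the uniqueness theorems of Kwong \cite{Kwong}, Pucci and Serrin \cite{PS} and Serrin and Tang \cite{ST}, the extremal functions form the set
\begin{equation}\label{eq:M}
\cM=\{c\,Q(\lambda(\cdot-x_0))\,:\,c\in\R,\ \lambda>0,\ x_0\in\R^n\},
\end{equation}
where $Q$ is the radial ground state of $-\Delta_pQ+Q^{q-1}=Q^{r-1}$. Formulas for $Q$ and $A$ are available only in exceptional cases. The main ones are the Sobolev endpoint $r=p^*$ \cite{Aubin,Talenti}, the Nash inequality $p=r=2$, $q=1$ \cite{CL}, and the two families of Del Pino and Dolbeault \cite{DD,DD03}, which for fixed $p$ are two segments in the plane of the parameters $(q,r)$.

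The stability problem, raised by Brezis and Lieb \cite{BL}, is to bound the distance from a function to the extremals by its deficit in the inequality. For the Sobolev inequality it is by now well understood. Bianchi and Egnell \cite{BE} solved it for $p=2$. After the works \cite{CFMP,FN,Neumayer}, Figalli and Zhang \cite{FZ} obtained gradient stability with the optimal exponent $\max\{2,p\}$ for all $1<p<n$. Effective constants were found by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for $p=2$, and by Zhou and Zou \cite{ZhouZou} for general $p$.

Much less is known for \eqref{eq:GNS}. Carlen and Figalli \cite{CF}, Seuffert \cite{Seuffert} and Nguyen \cite{Nguyen} treated inequalities of the family $p=2$, $q=t+1$, $r=2t$ by relating them to a Sobolev inequality in higher dimension. In particular, for $1<t<(2n+1)/(2n-3)$ and suitably normalized $u\geq0$, Nguyen proved that the deficit controls
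\begin{equation}\label{eq:Nguyen}
\int_{\R^n}|\na u-\na v|^2dx+\int_{\R^n}\big|u^{\frac{t+1}2}-v^{\frac{t+1}2}\big|^2dx
\end{equation}
for some $v\in\cM$. For the same family, the fast diffusion flow gives the improved inequalities of Dolbeault and Toscani \cite{DT} and, under a condition on the tails, the constructive estimates of Bonforte, Dolbeault, Nazaret and Simonov \cite{BDNS}. All these arguments rely on the explicit form of $Q$. Outside this family, Carlen, Frank and Lieb \cite{CFL} settled the case $p=q=2$ by the compactness method of Bianchi and Egnell, and Ruffini \cite{Ruffini} reduced stability in $L^r$, with a non-optimal exponent, to the radial case. See also \cite{ZZ} for more recent stability estimates for the GNS inequality. To our knowledge, no estimate covering the range \eqref{eq:range} was available, even in a weak norm.

In this paper we solve the problem in the whole range \eqref{eq:range}. For $u\not\equiv0$ the \emph{deficit} is
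\[
\deGNS[u]=\frac{A\,\|\na u\|_p^\theta\,\|u\|_q^{1-\theta}}{\|u\|_r}-1 .
\]
For $m\geq1$ and a number or vector $\xi$, let $V_m(\xi)=|\xi|^{(m-2)/2}\xi$, with $V_m(0)=0$. We measure the squared distance to the extremals by $\dGNS[u]=\inf_{v\in\cM}d(u,v)$, where
\[
d(u,v)=\frac{\|V_p(\na u)-V_p(\na v)\|_2^2}{\|\na u\|_p^p}
+\frac{\|V_q(u)-V_q(v)\|_2^2}{\|u\|_q^q}
+\frac{\|V_r(u)-V_r(v)\|_2^2}{\|u\|_r^r}.
\]
When $p=2$, $q=t+1$ and $u,v\geq0$, the first two numerators are the integrals in \eqref{eq:Nguyen}. Both $\deGNS$ and $\dGNS$ are invariant under translations, dilations and multiplication by nonzero constants. The choice $v=0$ shows that $\dGNS\leq3$.

Our main result says that these two functionals are equivalent.

\begin{theorem}\label{main}
Let $n\geq2$, $1<p<\infty$ and $1\leq q<r<p^*$. There is a constant $K$, depending only on $n,p,q,r$, such that every nonzero $u\in\Dpq$ satisfies
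\begin{equation}\label{eq:main}
K^{-1}\dGNS[u]\leq\min\{\deGNS[u],1\}\leq K\,\dGNS[u].
\end{equation}
\end{theorem}

No sign, symmetry or decay is assumed on $u$. The second inequality shows that, for small deficit, the remainder term can be improved only by a constant factor. The proof is constructive, in the sense that $K$ is obtained from finitely many values, extrema and integrals of functions of one variable built from $Q$. We do not track its dependence on the parameters.

In terms of the usual norms we obtain the following.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, there is $C=C(n,p,q,r)$ such that for every nonzero $u\in\Dpq$ one can find $v\in\cM$ with
\begin{align}
\Big(\frac{\|\na u-\na v\|_p}{\|\na u\|_p}\Big)^{\max\{2,p\}}
+\Big(\frac{\|u-v\|_q}{\|u\|_q}\Big)^{\max\{2,q\}}&\leq C\,\deGNS[u],\label{eq:norms}\\
\Big(\frac{\||u|^q-|v|^q\|_1}{\|u\|_q^q}\Big)^2+\Big(\frac{\||u|^r-|v|^r\|_1}{\|u\|_r^r}\Big)^2&\leq C\,\deGNS[u].\label{eq:densities}
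\end{align}
If $p,q\geq2$, then moreover
\begin{equation}\label{eq:Lr}
\Big(\frac{\|u-v\|_r}{\|u\|_r}\Big)^{\frac{pq}{\theta q+(1-\theta)p}}\leq C\,\deGNS[u].
\end{equation}
\end{corollary}

For example, the deficit in the sharp Nash inequality controls the squares of the relative distances to one extremal in $\dot H^1$, $L^1$ and $L^2$.

\begin{theorem}\label{optimal}
None of the five outer exponents in \eqref{eq:norms}, \eqref{eq:densities} and \eqref{eq:Lr} can be lowered, even if the corresponding term is considered alone.
\end{theorem}

For $p=2$, $q=t+1$, $r=2t$, the estimate \eqref{eq:Lr} is Corollary 1.2 in the 2017 preprint of \cite{Nguyen}. Its exponent was expected there to be improvable, and Theorem \ref{optimal} shows that it is not.

We now describe the method. Cordero-Erausquin, Nazaret and Villani \cite{CNV} proved the inequalities of Del Pino and Dolbeault by transporting a power of $u$ onto the same power of $Q$. For other exponents we transport $\psi(u)$ onto $\psi(Q)$, where $\psi$ is defined on the range of $Q$ by
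\[
\psi(Q(x))=\frac{|\na Q(x)|^p}{|x|^{p'}},\qquad p'=\frac p{p-1},
\]
and is continued by a suitable power. We prove that, for nonnegative $u$,
\begin{equation}\label{eq:hidden}
\int_{\R^n}\psi(u)\,dx=\int_{\R^n}\psi(Q)\,dx\quad\Longrightarrow\quad
S(u):=\frac{\|\na u\|_p^p}p+\frac{\|u\|_q^q}q-\frac{\|u\|_r^r}r\geq S(Q),
\end{equation}
and that $S(u)-S(Q)$ is a sum of explicit nonnegative terms. This gives a mass transportation proof of the sharp form of \eqref{eq:GNS} for all exponents \eqref{eq:range}. Neither the uniqueness nor the nondegeneracy of $Q$ is used, and uniqueness comes out as a consequence (Remark \ref{unique}).

A transport scheme for general densities was developed by Agueh, Ghoussoub and Kang \cite{AGK}. The idea of adapting it to a general GNS inequality, by writing $|x|^{p'}$ as a function of $Q$, is due to Agueh \cite{Agueh06,Agueh08}, and transport proofs in dimension one are given in \cite{Agueh06,DELL,Nguyen1D}. In dimension $n\geq2$ the scheme requires McCann's displacement convexity condition \cite{McCann97}, for a function which is not known explicitly. Our key observation is that this condition is a sign condition on the Pohozaev type function of Erbe and Tang \cite{ET}, which is also the main tool in \cite{PS,ST}, and that it holds strictly for all exponents \eqref{eq:range}.

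As in the work of Figalli, Maggi and Pratelli \cite{FMP}, stability then amounts to showing that the transport map is close to a translation. A rough bound follows from the quantitative isoperimetric inequality \cite{FuMP,FMP}: if $F\subset\R^n$ has finite measure and $F^*$ is the centered ball of the same measure, then
\begin{equation}\label{eq:iso}
\min_{z\in\R^n}\frac{|F\triangle(z+F^*)|^2}{|F|^2}\leq C(n)\,\frac{\Per(F)-\Per(F^*)}{\Per(F^*)},
\end{equation}
with an explicit $C(n)$. The monotonicity of the map turns the rough bound into a uniform one, and this in turn gives an estimate of the optimal order away from the tails. The tails are absorbed because $q<r$.

Section \S2 contains the proofs of \eqref{eq:hidden}, Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{optimal} is proved in Section \S3.

\section{Proof of Theorem \ref{main}}
We write $B_\rho$ for the open ball of radius $\rho$ centered at the origin, and we identify a radial function with its profile. For $s>0$ let
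\[
N(s)=s^{r-1}-s^{q-1},\qquad G(s)=\frac{s^r}r-\frac{s^q}q ,
\]
and put
\[
\nu=\frac1p-\frac1n<\frac1r,\qquad \beta=r\Big(\frac\theta p+\frac{1-\theta}q\Big)=1+\frac{r\theta}n .
\]

\subsection{From the ground state to displacement convexity}
By a \emph{ground state} we mean a nonzero, nonnegative, radially nonincreasing function $Q\in\Dpq\cap C^1(\R^n)$ such that
\begin{equation}\label{eq:ODE}
(\rho^{n-1}|Q'|^{p-1})'=\rho^{n-1}N(Q)\quad\text{on }(0,R),\qquad R=\sup\{\rho:Q(\rho)>0\}\leq\infty .
\end{equation}
We recall the standard proof of existence. By the P\'olya--Szeg\H o principle, \eqref{eq:GNS} has a radially nonincreasing optimizing sequence with $\|\na u\|_p=\|u\|_q=1$. It is bounded in $L^s$ for some $s>r$, hence dominated by $C\min\{|x|^{-n/q},|x|^{-n/s}\}\in L^r$, and Helly's theorem yields an extremal $Q$. After multiplication by a constant and a dilation, $-\Delta_pQ=N(Q)$ in $\{Q>0\}$ and $|\Delta_pQ|\leq2(1+Q^{r-1})$ in $\R^n$. The growth being subcritical, $Q$ is bounded \cite{Serrin}. So the radial field $|\na Q|^{p-2}\na Q$ has bounded divergence and is therefore continuous.

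From now on $Q$ is any fixed ground state, $M=Q(0)$, and $\cM$ is defined by \eqref{eq:M}. The letters $c,C$ denote positive constants depending only on $n,p,q,r$ and $Q$. On $(0,R)$ define
\[
g=\frac{|Q'|^{p-1}}\rho,\qquad E=\frac{|Q'|^p}{p'}+G(Q),\qquad J=E\,N(Q)-n\,g\,G(Q).
\]
From \eqref{eq:ODE} we get
\begin{equation}\label{eq:gE}
\rho^ng=\int_0^\rho t^{n-1}N(Q(t))\,dt,\qquad \rho g'=N(Q)-ng,\qquad E'=-\frac{n-1}\rho|Q'|^p .
\end{equation}

\begin{lemma}\label{ground}
\begin{itemize}
\item[(i)] $Q'<0$ and $E>0$ on $(0,R)$, and $g,E\to0$ as $\rho\to R$.
\item[(ii)] $\|\na Q\|_p^p=\theta\|Q\|_r^r$, $\ \|Q\|_q^q=(1-\theta)\|Q\|_r^r$, and
\[
S(Q)=\frac{\beta-1}r\|Q\|_r^r=\frac1{n-1}\int_{B_R}E\,dx .
\]
\item[(iii)] $M>1$, and $\gamma:=MN(M)/G(M)$ satisfies $\gamma>r$ and $\gamma\nu<1$.
\item[(iv)] The functions $(ng-N(Q))/\rho^{p'}$ and $J/|Q'|^p$ are positive on $(0,R)$ and have finite positive limits at $0$.
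\end{itemize}
\end{lemma}

\begin{proof}
\emph{$\bullet$ Step 1: Proof of (i).} The function $\rho^ng$ is nonnegative and decreases where $Q<1$, so it is bounded. Hence $Q'$, $g$ and $E$ tend to $0$ as $\rho\to R$ (if $R<\infty$, use $Q\in C^1$). Since $E$ is nonincreasing, $E\geq0$. If $Q'$ vanished at a point of $(0,R)$, then $\rho^ng$ would have a minimum there. This would give $Q=1$ and $E=G(1)<0$ at that point, which is impossible. So $Q'<0$, and then $E>0$.

\emph{$\bullet$ Step 2: The Pohozaev function.} Let $\Pi=\rho^n(E-n\nu gQ)$. By \eqref{eq:gE},
\begin{gather*}
(\rho^ngQ)'=\rho^{n-1}\big(QN(Q)-|Q'|^p\big),\\
\Pi'=n\rho^{n-1}\big(G(Q)-\nu QN(Q)\big)=n\rho^{n-1}\Big[\Big(\frac1r-\nu\Big)Q^r-\Big(\frac1q-\nu\Big)Q^q\Big].
\end{gather*}
Both $\rho^ngQ$ and $\Pi$ tend to $0$ at $0$ and at $R$. Indeed, if $R=\infty$, then $\rho^nE\to0$ because $E$ is monotone and integrable on $\R^n$. Integrating, we find
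\begin{equation}\label{eq:Poh}
\|Q\|_r^r-\|Q\|_q^q=\|\na Q\|_p^p,\qquad\int_{B_R}G(Q)\,dx=\nu\|\na Q\|_p^p ,
\end{equation}
and (ii) follows. The bracket in $\Pi'$ has the sign of $Q-s_*$, where $s_*>1$ is given by $s_*^{r-q}=(1/q-\nu)/(1/r-\nu)$. Consequently $M>s_*$ and $\Pi>0$ on $(0,R)$.

Next consider
\[
\kappa(s)=\frac{G(s)}{sN(s)}=\frac1r-\Big(\frac1q-\frac1r\Big)\frac1{s^{r-q}-1}.
\]
We have $\kappa'>0$ on $(0,1)$ and on $(1,\infty)$. Moreover $\kappa>1/q>\nu$ on $(0,1)$, and $\nu<\kappa<1/r$ on $(s_*,\infty)$. Since $G(M)=E(0)>0$ and $\gamma=1/\kappa(M)$, we obtain (iii).

\emph{$\bullet$ Step 3: The sign of $J$.} We have
\[
\rho^nJ=N(Q)\,\Pi-n\rho^ng\,\big(G(Q)-\nu QN(Q)\big).
\]
By Step 2, this is positive where $1\leq Q\leq s_*$. On the two remaining intervals we use the Erbe--Tang function
\[
P=\frac{\rho^nJ}{N(Q)}=\Pi-n\rho^ng\,h(Q),\qquad h(s)=s(\kappa(s)-\nu).
\]
As $\Pi'=n\rho^{n-1}N(Q)h(Q)$, we get
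\begin{equation}\label{eq:ET}
P'=n\rho^{n-1}|Q'|^p\,h'(Q),
\end{equation}
and $h'=\kappa-\nu+s\kappa'>0$ on $(0,1)\cup(s_*,\infty)$. Also $P\to0$ at $0$ and at $R$. Thus $P>0$ where $Q>s_*$, and $P<0$ where $Q<1$. In both cases $P$ has the sign of $N(Q)$, so $J>0$.

\emph{$\bullet$ Step 4: End of the proof of (iv).} Where $Q<1$ we have $N(Q)<0<g$. Where $Q\geq1$, an integration by parts gives
\begin{equation}\label{eq:ngN}
\rho^n(ng-N(Q))=\int_0^\rho t^nN'(Q)|Q'|\,dt>0,
\end{equation}
since $N'>0$ on $[1,\infty)$. Finally $|Q'|=(\rho g)^{p'-1}$ and $g(0+)=N(M)/n>0$. By \eqref{eq:ET} and \eqref{eq:ngN}, both $P$ and $\rho^n(ng-N(Q))$ are asymptotic to positive multiples of $\rho^{n+p'}$ as $\rho\to0$. This gives the two limits.
\end{proof}

We now define three functions on $(0,M]$ by
\[
\psi(Q(\rho))=g(\rho)^{p'},\qquad f(Q(\rho))=\frac{E(\rho)}{n-1},\qquad H(Q(\rho))=\frac{\rho^{p'}}{p'},\qquad 0\leq\rho<R .
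\]
We set $\psi(0)=f(0)=0$ and, for $s>M$,
\[
\psi(s)=\psi(M)\Big(\frac sM\Big)^\gamma,\qquad f(s)=f(M)\Big(\frac sM\Big)^{\gamma(n-1)/n}.
\]
Let $a=nf\psi^{1/n-1}$ and $b=\psi^{-1/n}$. For $s>0$ and $0<\sigma\leq M$ put
\begin{equation}\label{eq:defLambda}
\Lambda(s,\sigma)=\psi(s)\Big[a(s)b(\sigma)-H(\sigma)-\frac{f(\sigma)}{\psi(\sigma)}\Big]-G(s).
\end{equation}
If $\psi$ is viewed as a density and $f$ as the corresponding pressure, then the monotonicity of $a$ in the next lemma is McCann's condition.

\begin{lemma}\label{convexity}
The functions $\psi$ and $f$ are continuous and increasing on $[0,\infty)$. Moreover $f\in C^1(0,\infty)$ and $(f')^{p'}\leq\psi$. The derivatives $\psi'$ and $a'$ are continuous and positive on $(0,M]$, and $a$ is constant on $[M,\infty)$. Finally,
\begin{equation}\label{eq:Lambda}
\Lambda(s,\sigma)=\psi(s)\int_{\min\{s,M\}}^\sigma\big(a(t)-a(s)\big)|b'(t)|\,dt+\Gamma(s),
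\end{equation}
where $\Gamma(s)=0$ for $s\leq M$ and
\[
\Gamma(s)=s^\gamma\int_M^st^{-\gamma}N(t)\big(\gamma\kappa(t)-1\big)dt\qquad\text{for }s>M .
\]
Both terms in \eqref{eq:Lambda} are nonnegative.
\end{lemma}

\begin{proof}
At $s=Q(\rho)$, the relations \eqref{eq:gE} and $|Q'|=(\rho g)^{p'-1}$ give
\[
f'=g=\psi^{1/p'},\qquad H'=-\frac{f'}\psi,\qquad \psi'=p'\,\frac{ng-N}{\rho^{p'}},\qquad (n-1)f=\psi H+G,
\]
and
\[
\frac{a'}a=\frac{(n-1)g}E-\frac{(n-1)p'}n\,\frac{ng-N}{|Q'|^p}=\frac{(n-1)p'}{nE}\,\frac J{|Q'|^p}.
\]
So the assertions on $\psi,f,a$ in $[0,M]$ follow from Lemma \ref{ground}. For $s>M$, the function $a$ is constant by definition, and $\gamma\nu<1$ gives
\[
f'(s)=\frac{N(M)}n\Big(\frac sM\Big)^{\gamma-\frac\gamma n-1}\leq\frac{N(M)}n\Big(\frac sM\Big)^{\gamma-\frac\gamma p}=\psi(s)^{1/p'} .
\]

On $(0,M]$ we have $(H+f/\psi)'=-f\psi'/\psi^2=ab'$. Therefore
\[
\partial_\sigma\Lambda(s,\sigma)=\psi(s)\big(a(\sigma)-a(s)\big)|b'(\sigma)| .
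\]
For $s\leq M$ we have $\Lambda(s,s)=(n-1)f-\psi H-G=0$. For $s>M$ we have $\Lambda(s,M)=G(M)(s/M)^\gamma-G(s)$, which equals $\Gamma(s)$ because $(s^{-\gamma}G)'=s^{-\gamma}N(1-\gamma\kappa)$. This proves \eqref{eq:Lambda}. The two terms are nonnegative since $a$ is nondecreasing, $\gamma\kappa(M)=1$ and $\kappa'>0$.
\end{proof}

\subsection{From mass transportation to the GNS inequality}
Let $\cL$ be the set of nonnegative Lipschitz functions on $\R^n$ with compact support. We call $u\in\cL$ \emph{admissible} if $\int\psi(u)\,dx=\int\psi(Q)\,dx$. The last integral is finite, since $\psi(Q)$ is bounded and $\psi(Q)|x|^{p'}=|\na Q|^p$.

Let $u$ be admissible and $U=\{u>0\}$. By the theorem of Brenier and McCann \cite{Brenier,McCann95}, there is a convex function $\vphi:\R^n\to(-\infty,\infty]$ whose gradient $T=\na\vphi$ pushes $\psi(u)\,dx$ forward to $\psi(Q)\,dx$. As $U$ is open, it lies in the interior of $\{\vphi<\infty\}$. In that interior $T$ is locally bounded, and $DT$ is a measure with values in the nonnegative symmetric matrices. We denote the density of its absolutely continuous part by $\na^2\vphi$, and we split its trace as $\Delta\vphi=\Delta_a\vphi\,dx+\Delta_s\vphi$, with $\Delta_s\vphi\geq0$ singular. Put
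\[
\sigma(x)=Q(T(x)),\qquad j(x)=(\det\na^2\vphi(x))^{1/n}.
\]
The Monge--Amp\`ere equation holds almost everywhere \cite{McCann97}, that is,
\begin{equation}\label{eq:MA}
\psi(u)=\psi(\sigma)\,j^n\qquad\text{a.e. in }U .
\end{equation}
We have $\Delta_a\vphi\geq nj$ by the arithmetic--geometric mean inequality. By Young's inequality and Lemma \ref{convexity},
\[
Y:=\frac{|\na u|^p}p+f'(u)\na u\cdot T+\psi(u)\frac{|T|^{p'}}{p'}\geq0\qquad\text{a.e. in }U .
\]
Hence the following identity implies \eqref{eq:hidden} for $u\in\cL$.

\begin{proposition}\label{identity}
Every admissible $u$ satisfies
\begin{equation}\label{eq:identity}
S(u)-S(Q)=\int_U\Big[Y+f(u)(\Delta_a\vphi-nj)+\Lambda(u,\sigma)\Big]dx+\int_Uf(u)\,d\Delta_s\vphi .
\end{equation}
\end{proposition}

\begin{proof}
We have $\int_U\psi(u)|T|^{p'}dx=\|\na Q\|_p^p<\infty$, so $f'(u)|\na u||T|$ is integrable on $U$. For $t>0$, the function $(f(u)-t)_+$ is Lipschitz with compact support in $U$. Integrating it against $\Delta\vphi$ and letting $t\to0$, we get
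\[
\int_Uf(u)\,d\Delta\vphi=-\int_Uf'(u)\na u\cdot T\,dx<\infty .
\]
By \eqref{eq:defLambda} and \eqref{eq:MA},
\[
\Lambda(u,\sigma)=nf(u)j-\psi(u)\frac{|T|^{p'}}{p'}-\psi(u)\frac{f(\sigma)}{\psi(\sigma)}-G(u).
\]
The transport condition and Lemma \ref{ground}(ii) give
\[
\int_U\psi(u)\frac{f(\sigma)}{\psi(\sigma)}\,dx=\int_{B_R}f(Q)\,dx=S(Q).
\]
Inserting these three relations in the right side of \eqref{eq:identity}, we obtain the left side.
\end{proof}

The constraint can always be met by a rescaling, at a cost controlled by the deficit.

\begin{proposition}\label{bridge}
The ground state $Q$ is an extremal of \eqref{eq:GNS}. For each nonzero $u\in\cL$ there is an admissible function $\tilde u=c_1u(c_2\,\cdot)$, with $c_1,c_2>0$, such that
\[
S(\tilde u)\leq(1+\deGNS[u])^{n/\theta}S(Q),\qquad
\frac{\|\na\tilde u\|_p^p}{\|\na Q\|_p^p}=\frac{\|\tilde u\|_q^q}{\|Q\|_q^q}\geq1-\frac1\beta .
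\]
\end{proposition}

\begin{proof}
Define $\delta>-1$ as $\deGNS[u]$, but with $A$ replaced by $\|Q\|_r\|\na Q\|_p^{-\theta}\|Q\|_q^{\theta-1}$. Since $1/q>\nu$, for each $\lambda>0$ there is a unique function $u_\lambda$ of the form $c_1u(c_2\,\cdot)$ with
\[
\|\na u_\lambda\|_p^p=\lambda\|\na Q\|_p^p,\qquad\|u_\lambda\|_q^q=\lambda\|Q\|_q^q .
\]
By Lemma \ref{ground}(ii) and a maximization in $\lambda$,
\begin{equation}\label{eq:path}
S(u_\lambda)=\frac{\|Q\|_r^r}r\Big(\beta\lambda-\frac{\lambda^\beta}{(1+\delta)^r}\Big)\leq(1+\delta)^{n/\theta}S(Q).
\end{equation}
Let $\lambda<1-1/\beta$. For $0<t\leq1$ we have $S(tu_\lambda)\leq\beta\lambda\|Q\|_r^r/r<S(Q)$, so $tu_\lambda$ is not admissible, by Proposition \ref{identity}. By continuity in $t$, it follows that $\int\psi(u_\lambda)\,dx<\int\psi(Q)\,dx$. On the other hand, with $\alpha=p/(pq+n(p-q))>0$,
\[
\int_{\R^n}\psi(u_\lambda)\,dx=\lambda^{1-q\alpha}\int_{\R^n}\psi(\lambda^\alpha u_1)\,dx\to\infty\qquad\text{as }\lambda\to\infty,
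\]
because $\gamma>q$. So $\tilde u=u_\lambda$ is admissible for some $\lambda\geq1-1/\beta$. Proposition \ref{identity} and \eqref{eq:path} now give $\delta\geq0$. Applying this to $|u|$ for all $u\in C_0^\infty(\R^n)$, we see that $Q$ is an extremal. Thus $\delta=\deGNS[u]$.
\end{proof}

\subsection{Controlling the transport map}
In this subsection we fix $0<\tau\leq M/8$, and all constants may also depend on $\tau$. Our goal is the following estimate.

\begin{proposition}\label{bulk}
There are $\ep_\tau,C_\tau>0$ with the following property. If $u$ is admissible and $S(u)-S(Q)\leq\ep$ with $0<\ep\leq\ep_\tau$, then some translate $v$ of $Q$ satisfies
\[
\int_{\{\max\{u,v\}>7\tau\}}\big(u^{r/2}-v^{r/2}\big)^2dx\leq C_\tau\,\ep .
\]
\end{proposition}

We need two lemmas. The first uses the strict monotonicity of $a$.

\begin{lemma}\label{coercive}
Let $s>0$, $0<\sigma\leq M$ and $j=(\psi(s)/\psi(\sigma))^{1/n}$. Then
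\begin{align}
\Lambda(s,\sigma)&\geq c\big[(s^{r/2}-\sigma^{r/2})^2+(\sqrt j-1)^2\big]&&\text{if }s\geq\tau,\label{eq:co1}\\
\Lambda(s,\sigma)&\geq c\,\psi(s)&&\text{if }s\geq2M,\text{ or if }s\leq2\tau\text{ and }\sigma\geq3\tau.\label{eq:co2}
\end{align}
\end{lemma}

\begin{proof}
Since $\gamma\kappa(M)=1$ and $\kappa'>0$, we have $\Gamma(s)\geq c(s-M)^2$ on $[M,2M]$ and $\Gamma(s)\geq cs^\gamma$ on $[2M,\infty)$. If $s\leq2\tau$ and $\sigma\geq3\tau$, the integral in \eqref{eq:Lambda} is at least $\int_{2\tau}^{3\tau}(a(t)-a(2\tau))|b'(t)|\,dt>0$. This proves \eqref{eq:co2}.

Suppose that $\tau\leq s\leq2M$ and $\sigma\geq\tau/2$. As $a'$ and $|b'|$ are bounded below on $[\tau/2,M]$, \eqref{eq:Lambda} gives $\Lambda\geq c(s-\sigma)^2$, and \eqref{eq:co1} follows. In the remaining cases with $s\geq\tau$ we have $\Lambda\geq c\,\psi(s)b(\sigma)$. Indeed, for $s\geq2M$ and $\sigma\geq\tau/2$ this follows from \eqref{eq:co2}, while for $\sigma<\tau/2$,
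\[
\Lambda\geq\psi(s)\big(a(\tau)-a(3\tau/4)\big)\big(b(\sigma)-b(3\tau/4)\big)\geq c\,\psi(s)b(\sigma).
\]
Finally $\psi(s)b(\sigma)\geq c(1+s^r+j)$ for $s\geq\tau$, because $\psi(s)b(\sigma)=\psi(s)^{1-1/n}j$, $b(\sigma)\geq b(M)$ and $\gamma>r$.
\end{proof}

The second lemma is a Poincar\'e inequality, with an error term, on almost isoperimetric sets.

\begin{lemma}\label{nearball}
Let $F$ be a bounded set with $|F|\leq L$ and $\Per(F)-\Per(F^*)\leq\alpha^4$, where $0<\alpha<1$. Let $O\supset\overline F$ be open and $h\in BV(O)$. Then there is $h_0\in\R$ such that
\[
\int_F\min\{1,|h-h_0|\}\,dx\leq C(n,L)\big(|Dh|(O)+\alpha\big).
\]
\end{lemma}

\begin{proof}
Here $C$ depends only on $n$ and $L$, and we may assume $|F|>0$. Let $\rho$ be the radius of $F^*$. By \eqref{eq:iso}, after a translation, $|F\triangle B_\rho|\leq C\rho^{(n+1)/2}\alpha^2\leq C\rho\alpha^2$. For a.e.\ $\rho'$, the ball $B'=B_{\rho'}$ satisfies
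\[
\Per(F^*)\leq\Per(F\cup B')=\Per(F)-\Per(F;B')+\mathcal H^{n-1}(\partial B'\setminus F),
\]
where we used the isoperimetric inequality. By averaging, we can choose such a $\rho'$ in $((1-\alpha)\rho,\rho)$ with $\mathcal H^{n-1}(\partial B'\setminus F)\leq C\alpha$. Then
\[
\Per(F;B')+|F\setminus B'|\leq C\alpha .
\]
Let $h_0$ be a median of $h$ on $F\cap B'$. Each of the functions $w_\pm=\mathbf 1_F\min\{1,(h-h_0)_\pm\}$ vanishes on at least half of $B'$. The Poincar\'e inequality in $B'$ gives
\[
\int_{B'}w_\pm\,dx\leq C|Dw_\pm|(B')\leq C\big(|Dh|(O)+\Per(F;B')\big),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bulk}]
Each term on the right side of \eqref{eq:identity} is at most $\ep$. We take $\ep_\tau\leq1$, and we shall decrease it finitely many times. Define $\rho_k$ by $Q(\rho_k)=k\tau$ for $k=3,4,5,6$, and set
\[
\eta=\tfrac18\min\{1,\ \rho_3-\rho_4,\ \rho_4-\rho_5,\ \rho_5-\rho_6\},\qquad B=B_{\rho_5},\qquad U_\tau=\{u>\tau\}.
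\]
Since $u$ is admissible, $|U_\tau|\leq C$.

\medskip
\emph{$\bullet$ Step 1: There are a function $k\geq0$ and a measure $\omega\geq0$ on $U_\tau$ such that}
\begin{equation}\label{eq:DT}
|D(T-x)|\leq k\,dx+\omega\quad\text{on }U_\tau,\qquad\int_{U_\tau}k^2dx+\omega(U_\tau)\leq C\ep .
\end{equation}
Let $e=(\Delta_a\vphi-nj)+(\sqrt j-1)^2$. By \eqref{eq:identity}, \eqref{eq:MA}, \eqref{eq:co1} and the bound $f(u)\geq f(\tau)$ on $U_\tau$,
\[
\int_{U_\tau}e\,dx+\Delta_s\vphi(U_\tau)\leq C\ep .
\]
Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\na^2\vphi$. Replacing both $\lambda_1$ and $\lambda_n$ by $\sqrt{\lambda_1\lambda_n}$ and applying the arithmetic--geometric mean inequality, we get $\Delta_a\vphi-nj\geq(\sqrt{\lambda_n}-\sqrt{\lambda_1})^2$. As $\lambda_1\leq j\leq\lambda_n$, it follows that $(\sqrt{\lambda_i}-1)^2\leq2e$, and so $|\lambda_i-1|\leq C(\sqrt e+e)$. The singular part of $DT$ is bounded by its trace. Hence \eqref{eq:DT} holds with $k=C\sqrt e$ and $\omega=C(e\,dx+\Delta_s\vphi)$.

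\medskip
\emph{$\bullet$ Step 2: $T$ is close in measure to a translation.} The symmetric decreasing rearrangement $u^*$ is admissible too. Thus $S(u^*)\geq S(Q)$, and $\|\na u\|_p^p-\|\na u^*\|_p^p\leq p\ep$. Let $F_t=\{u>t\}$ and $\mu(t)=|F_t|$. By the coarea formula and H\"older's inequality, for a.e.\ $t\in(0,\max u)$,
\[
-\frac d{dt}\int_{F_t}|\na u|^pdx\geq\Per(F_t)^p\,|\mu'(t)|^{1-p},
\]
with equality when $u$ is replaced by $u^*$ (see \cite{BZ,CianchiFusco}). Since $x^p-y^p\geq(x-y)^p$ for $x\geq y\geq0$, we obtain
\[
\int_0^{\max u}\big(\Per(F_t)-\Per(F_t^*)\big)^p|\mu'(t)|^{1-p}dt\leq p\ep .
\]
By H\"older's inequality again,
\[
\int_\tau^{2\tau}\big(\Per(F_t)-\Per(F_t^*)\big)dt\leq(p\ep)^{1/p}|U_\tau|^{1/p'}.
\]
So there is $t\in(\tau,2\tau)$ with $\Per(F_t)-\Per(F_t^*)\leq C\ep^{1/p}$. By \eqref{eq:DT} we have $|D(T-x)|(U_\tau)\leq C\sqrt\ep$. We apply Lemma \ref{nearball} to the components of $T-x$, with $F=F_t$ and $O=U_\tau$. After translating $u$, we may assume that the resulting constants $h_0$ vanish. Then
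\[
\int_{\{u>2\tau\}}\min\{1,|T-x|\}\,dx\leq C\ep^{1/(4p)}.
\]
Let $X=\{x\in U:\sigma(x)>3\tau,\ |T(x)-x|>\eta\}$. Using the last estimate where $2\tau<u<2M$, and \eqref{eq:co2} elsewhere, we find
\begin{equation}\label{eq:X}
\int_X\psi(u)\,dx\leq C\ep^{1/(4p)}<\psi(3\tau)|B_\eta|,
\end{equation}
provided that $\ep_\tau$ is small.

\medskip
\emph{$\bullet$ Step 3: $\vphi$ is finite near $\overline B$, and at every point $x$ where $\vphi$ is differentiable,}
\begin{equation}\label{eq:uniform}
x\in B\ \text{ or }\ T(x)\in B\qquad\Longrightarrow\qquad|T(x)-x|\leq8\eta .
\end{equation}
Let $|y|\leq\rho_4$. The ball $y+B_\eta$ lies in $B_{\rho_3}$, so its preimage under $T$ has $\psi(u)\,dx$-measure at least $\psi(3\tau)|B_\eta|$. By \eqref{eq:X}, this preimage contains a point $x_y\in U\setminus X$ where $\vphi$ is differentiable. Thus
\begin{equation}\label{eq:net}
|T(x_y)-y|\leq\eta,\qquad|x_y-y|\leq2\eta .
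\end{equation}
If a point $z\in\overline B$ were not interior to the convex set $\{\vphi<\infty\}$, this set would lie in a half space with $z$ on its boundary. Then some $y$ with $|y-z|=4\eta$ would be at distance at least $4\eta$ from it, contradicting \eqref{eq:net}.

Now suppose that \eqref{eq:uniform} fails at $x$. Let $y$ be the point of the segment $[x,T(x)]$ at distance $4\eta$ from an endpoint lying in $B$. Then $|y|\leq\rho_4$. The vectors $x-y$ and $T(x)-y$ have opposite directions and lengths at least $4\eta$. By \eqref{eq:net}, they make angles at most $\pi/6$ with $x-x_y$ and $T(x)-T(x_y)$ respectively. Hence $(x-x_y)\cdot(T(x)-T(x_y))<0$, contradicting the convexity of $\vphi$.

In particular $T\in BV(B)$ and, up to null sets,
\begin{equation}\label{eq:sigma}
\sigma\geq4\tau\quad\text{in }B,\qquad\sigma\leq6\tau\quad\text{in }U\setminus B .
\end{equation}

\medskip
\emph{$\bullet$ Step 4: The part of $B$ where $u$ is small.} Let $\chi=\min\{1,(u-\tau)_+/\tau\}$. We claim that
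\begin{equation}\label{eq:chi}
\int_B|\na\chi|\,dx+\int_B(1-\chi)\,dx\leq C\ep .
\end{equation}
On $B\cap\{\tau<u<2\tau\}$ we have $\Lambda(u,\sigma)\geq c$, by \eqref{eq:sigma} and \eqref{eq:co2}. Also $f'(u)|T|\leq C$ there, so that $|\na u|\leq C(1+Y)\leq C(\Lambda(u,\sigma)+Y)$. This bounds the first integral.

By \eqref{eq:sigma}, the set $U\cap\{\sigma>6\tau\}$ lies in $B$, and its $\psi(u)\,dx$-measure is $\int_{B_{\rho_6}}\psi(Q)\,dx$. By \eqref{eq:co2}, at most $C\ep$ of this measure lies outside $\{2\tau<u<2M\}$. Thus $|B\cap\{\chi=1\}|\geq c$ if $\ep_\tau$ is small, and the Poincar\'e inequality bounds the second integral by a multiple of the first.

\medskip
\emph{$\bullet$ Step 5: There is $x_0$ with $|x_0|\leq8\eta$ and}
\begin{equation}\label{eq:L2}
\int_B|T(x)-(x-x_0)|^2dx\leq C\ep .
\end{equation}
Let $w=\chi\,(T-x)\in BV(B)$, and let $-x_0$ be its mean value on $B$. By \eqref{eq:uniform}, $|w|\leq8\eta$ and $|x_0|\leq8\eta$. Extend $k$ and $\omega$ by zero. Since $\chi$ vanishes outside $U_\tau$, \eqref{eq:DT} and \eqref{eq:chi} give
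\[
|Dw|\leq k\,dx+\tilde\omega\quad\text{on }B,\qquad\tilde\omega=\omega+8\eta|\na\chi|\,dx,\qquad\tilde\omega(B)\leq C\ep .
\]
The pointwise Poincar\'e inequality \cite[Lemma 7.16]{GT}, which extends to $BV$ by approximation, says that for a.e.\ $x\in B$
\[
|w(x)+x_0|\leq C\int_B\frac{k(y)\,dy}{|x-y|^{n-1}}+C\int_B\frac{d\tilde\omega(y)}{|x-y|^{n-1}}=:w_1(x)+w_2(x).
\]
The kernel is locally integrable, so $\int_B(w_1^2+w_2)\,dx\leq C\ep$. As $|w+x_0|\leq16\eta\leq2$, we have $|w+x_0|^2\leq4w_1^2$ where $w_1\geq w_2$, and $|w+x_0|^2\leq4w_2$ elsewhere. Therefore $\int_B|w+x_0|^2dx\leq C\ep$. Since $|T-x-w|\leq1-\chi$ in $B$, \eqref{eq:L2} follows from \eqref{eq:chi}.

\medskip
\emph{$\bullet$ Step 6: Conclusion.} Let $v=Q(\cdot-x_0)$. For a.e.\ $x\in B$, both $T(x)$ and $x-x_0$ lie in $B_{\rho_4}$, where $Q^{r/2}$ is Lipschitz. Hence, by \eqref{eq:co1},
\[
\int_B(u^{r/2}-v^{r/2})^2dx\leq M^r|B\setminus U_\tau|+C\int_{B\cap U_\tau}\big(\Lambda(u,\sigma)+|T-(x-x_0)|^2\big)dx .
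\]
The right side is at most $C\ep$ by \eqref{eq:chi}, \eqref{eq:identity} and \eqref{eq:L2}. Outside $B$ we have $v\leq6\tau$, so it remains to consider $\{u>7\tau\}\setminus B$. There $\sigma\leq6\tau$ by \eqref{eq:sigma}, and
\[
(u^{r/2}-v^{r/2})^2\leq u^r\leq C(u^{r/2}-\sigma^{r/2})^2\leq C\Lambda(u,\sigma).
\]
Integrating this inequality completes the proof.
\end{proof}

\subsection{Controlling the tails}
From here on, constants do not depend on $\tau$ unless this is indicated. For $m>1$ we use the standard equivalences (see for instance \cite{DE})
\begin{equation}\label{eq:V}
\frac{|\xi|^m-|\zeta|^m}m-|\zeta|^{m-2}\zeta\cdot(\xi-\zeta)\asymp(|\zeta|+|\xi-\zeta|)^{m-2}|\xi-\zeta|^2\asymp|V_m(\xi)-V_m(\zeta)|^2,
\end{equation}
with constants depending only on $m$. Let $u$ be Lipschitz with compact support, and let $v$ be a translate of $Q$. We denote by $\cB_p$ the integral over $\R^n$ of the left side of \eqref{eq:V} with $(m,\xi,\zeta)=(p,\na u,\na v)$. Likewise $\cB_q$ and $\cB_r$ correspond to $(q,u,v)$ and $(r,u,v)$, where $v^{q-1}$ means $\mathbf 1_{\{v>0\}}$ if $q=1$. Testing the equation of $v$ with $u$ and using \eqref{eq:Poh}, we see that the linear terms cancel:
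\begin{equation}\label{eq:Bregman}
S(u)-S(Q)=\cB_p+\cB_q-\cB_r .
\end{equation}
This identity will turn Proposition \ref{bulk} into a gradient estimate; compare the use of convexity in \cite{Neumayer}.

When $q=1$ and $u\geq0$ we have only $\cB_q=\int_{\{v=0\}}u\,dx$. The missing convexity is supplied by a Hardy type inequality at the free boundary.

\begin{lemma}\label{Hardy}
Let $q=1$. Then $R<\infty$, and every $u\in\cL$ satisfies
\[
\int_{\{|x|>R/2\}}(\sqrt u-\sqrt Q)^2dx\leq C\Big(\|V_p(\na u)-V_p(\na Q)\|_2^2+\int_{\{|x|>R\}}u\,dx\Big).
\]
\end{lemma}

\begin{proof}
We have $N(Q)\to-1$ as $\rho\to R$. Since $g>0$, \eqref{eq:gE} forces $R<\infty$, and \eqref{eq:ODE} gives $|Q'|^{p-1}\sim R-\rho$. Writing $t=R-\rho$, we thus have $|Q'|\asymp t^{p'-1}$ and $Q\asymp t^{p'}$ for $0<t\leq R/2$.

Fix a ray from the origin, and regard $w=u-Q$ on it as a function of $t\in(-\infty,R/2]$. Let $\Theta=(|Q'|+|w'|)^{p-2}|w'|^2$. This expression is increasing in $|w'|$, so \eqref{eq:V} gives $\Theta\leq C|V_p(\na u)-V_p(\na Q)|^2$. For $t>0$ put
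\[
\ell=t+|w|^{1/p'},\qquad\Phi=w^2\ell^{-p'},\qquad\Psi=w^2\ell^{1-p'} .
\]
As $u+Q\geq\max\{Q,|w|\}\geq c\ell^{p'}$, we have $(\sqrt u-\sqrt Q)^2\leq C\Phi$. Considered as a function of $(t,w)$, $\Psi$ satisfies $\partial_t\Psi=-(p'-1)\Phi$ and $|\partial_w\Psi|\leq2|w|\ell^{1-p'}$. Integrating along the ray and using $\Psi\geq0$, we get
\begin{equation}\label{eq:H1}
(p'-1)\int_0^{R/2}\Phi\,dt\leq w(0)^{1+1/p'}+2\int_0^{R/2}|w||w'|\ell^{1-p'}dt .
\end{equation}
With $\alpha=(p'-1)/4$, we claim that
\begin{equation}\label{eq:H2}
|w||w'|\ell^{1-p'}\leq\alpha\Phi+C\Theta .
\end{equation}
This is clear if $|w'|\leq\alpha|w|/\ell$. If $|w'|\geq\ell^{p'-1}$, then $|Q'|\leq C|w'|$, and the left side is at most $\ell|w'|\leq|w'|^p\leq C\Theta$. There remains the case $\alpha|w|/\ell<|w'|<\ell^{p'-1}$. Since $t\geq\ell/2$ or $|w|\geq(\ell/2)^{p'}$, we then have $|Q'|+|w'|\asymp\ell^{p'-1}$. Hence $\Theta\geq c\ell^{2-p'}|w'|^2\geq c\alpha|w||w'|\ell^{1-p'}$, and the claim is proved.

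For $t<0$ we have $w=u$ and $\Theta=|w'|^p$. As $u$ has compact support,
\[
w(0)^{1+1/p'}\leq C\int_{-\infty}^0w^{1/p'}|w'|\,dt\leq C\int_{-\infty}^0(u+\Theta)\,dt .
\]
Together with \eqref{eq:H1} and \eqref{eq:H2}, this yields
\[
\int_0^{R/2}\Phi\,dt\leq C\int_{-\infty}^{R/2}\Theta\,dt+C\int_{-\infty}^0u\,dt .
\]
We conclude by integrating over all rays, since $\rho^{n-1}$ is bounded above on $(R/2,R)$ and below on $(R/2,\infty)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The maps $V_m$ are continuous from $L^m$ to $L^2$. Hence $\deGNS$ and $\dGNS$ are continuous on $\Dpq\setminus\{0\}$, and it suffices to consider Lipschitz functions with compact support.

\medskip
\emph{$\bullet$ Step 1: The lower bound for $u\geq0$.} Let $\tau\leq M/8$, with $7\tau<Q(R/2)$ if $q=1$. Let $u,\ep,v$ be as in Proposition \ref{bulk}, and $Z=\{\max\{u,v\}\leq7\tau\}$. By \eqref{eq:V}, and by Lemma \ref{Hardy} if $q=1$,
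\begin{equation}\label{eq:tail}
\|V_p(\na u)-V_p(\na v)\|_2^2+\int_Z(u^{q/2}-v^{q/2})^2dx\leq C(\cB_p+\cB_q).
\end{equation}
We also have the pointwise equivalence
\begin{equation}\label{eq:powers}
(u^{r/2}-v^{r/2})^2\asymp\max\{u,v\}^{r-q}\,(u^{q/2}-v^{q/2})^2 .
\end{equation}
Combining these two facts with \eqref{eq:Bregman}, \eqref{eq:V} and Proposition \ref{bulk}, we obtain
\[
\cB_p+\cB_q\leq\ep+\cB_r\leq(1+CC_\tau)\ep+C_1\tau^{r-q}(\cB_p+\cB_q),
\]
where $C_1$ does not depend on $\tau$. We now fix $\tau$ so that $C_1\tau^{r-q}\leq1/2$. Then $\cB_p+\cB_q\leq C\ep$. Using \eqref{eq:powers} together with \eqref{eq:tail} on $Z$, and with Proposition \ref{bulk} outside $Z$, we arrive at
\begin{equation}\label{eq:strong}
\|V_p(\na u)-V_p(\na v)\|_2^2+\|u^{q/2}-v^{q/2}\|_2^2+\|u^{r/2}-v^{r/2}\|_2^2\leq C\ep .
\end{equation}

Now let $u\in\cL$ be nonzero with $\deGNS[u]\leq\delta_0$, where $\delta_0\leq1$ is small. The function $\tilde u$ of Proposition \ref{bridge} satisfies $S(\tilde u)-S(Q)\leq C\deGNS[u]<\ep_\tau$. The norms $\|\na\tilde u\|_p$ and $\|\tilde u\|_q$ are bounded below, and so is $\|\tilde u\|_r$ since the deficit is at most $1$. Thus \eqref{eq:strong} gives $\dGNS[u]=\dGNS[\tilde u]\leq C\deGNS[u]$. If $\deGNS[u]>\delta_0$, we simply use $\dGNS\leq3$.

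\medskip
\emph{$\bullet$ Step 2: The lower bound without the sign condition.} We split $u$ into its positive and negative parts, as in \cite{CFMP,Nguyen}. We may assume that $\delta:=\deGNS[u]\leq1$ and $\|\na u\|_p=\|u\|_q=1$. Let
\[
e_\pm=\frac r\beta\Big(\frac\theta p\|\na u_\pm\|_p^p+\frac{1-\theta}q\|u_\pm\|_q^q\Big).
\]
Then $e_++e_-=1$, and we may assume $e_-\leq e_+$. By \eqref{eq:GNS} and the weighted arithmetic--geometric mean inequality,
\[
\|u_\pm\|_r^r\leq A^re_\pm^\beta=(1+\delta)^r\|u\|_r^r\,e_\pm^\beta .
\]
Adding, we get $(1+\delta)^{-r}\leq e_+^\beta+e_-^\beta\leq e_+^{\beta-1}$, and therefore $e_-\leq1-(1+\delta)^{-n/\theta}\leq n\delta/\theta$. For any $v$ it follows that
\[
d(u,v)\leq2d(|u|,v)+8\Big(\|\na u_-\|_p^p+\|u_-\|_q^q+\frac{\|u_-\|_r^r}{\|u\|_r^r}\Big)\leq2d(|u|,v)+C\delta .
\]
Since $\deGNS[|u|]=\delta$, Step 1 gives the first inequality in \eqref{eq:main}.

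\medskip
\emph{$\bullet$ Step 3: The upper bound.} It is enough to show that $\deGNS[u]\leq Cd(u,v)$ whenever $v\in\cM$ and $d(u,v)\leq1/4$. In this case $v\neq0$, and by invariance we may take $v=Q$. Each of the three ratios in
\[
\ln(1+\deGNS[u])=\frac\theta p\ln\frac{\|\na u\|_p^p}{\|\na Q\|_p^p}+\frac{1-\theta}q\ln\frac{\|u\|_q^q}{\|Q\|_q^q}-\frac1r\ln\frac{\|u\|_r^r}{\|Q\|_r^r}
\]
lies in $[4/9,4]$ and differs from $1$ by at most $Cd(u,Q)^{1/2}$. Expanding the logarithms and using Lemma \ref{ground}(ii) and \eqref{eq:Bregman}, we get
\[
\ln(1+\deGNS[u])\leq\frac{S(u)-S(Q)}{\|Q\|_r^r}+Cd(u,Q)\leq C\big(\cB_p+\cB_q+d(u,Q)\big).
\]
By \eqref{eq:V}, the right side is at most $Cd(u,Q)$. This remains true for $q=1$, since then
\[
\cB_q=2\int_{B_R}u_-\,dx+\int_{\R^n\setminus B_R}|u|\,dx\leq2\|V_1(u)-V_1(Q)\|_2^2 .
\]
This proves \eqref{eq:main}. By the next remark $Q$ is unique, so the constants depend only on $n,p,q,r$. \qed

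\begin{remark}\label{unique}
Our argument recovers the classification of the extremals and the uniqueness of the ground state. If $\deGNS[u]=0$, then $u$ is a limit in $\Dpq$ of functions $c_kQ(\lambda_k(\cdot-x_k))$. The convergence of the two norms forces $|c_k|$ and $\lambda_k$ to have positive limits, and $(x_k)$ is bounded because $u\neq0$. Hence $u\in\cM$. By Proposition \ref{bridge}, any other ground state $\tilde Q$ is an extremal, so $\tilde Q=cQ(\lambda\,\cdot)$. As $\beta\neq1$, Lemma \ref{ground}(ii) and equality in \eqref{eq:GNS} determine all three norms of a ground state. Therefore $c=\lambda=1$.
\end{remark}

\subsection{Proof of Corollary \ref{cor}}
If $\deGNS[u]\geq1$ we take $v=0$, and if $\deGNS[u]=0$ we take $v=u$. Otherwise we choose $v\in\cM$ with $d(u,v)\leq2K\deGNS[u]$. Each of the three norms of $v$ is then bounded by a multiple of the same norm of $u$.

Let $\xi,\zeta\in L^m$ be scalar or vector valued. If $m\geq2$, then \eqref{eq:V} gives $\|\xi-\zeta\|_m^m\leq C\|V_m(\xi)-V_m(\zeta)\|_2^2$. If $1\leq m<2$, then
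\[
|\xi-\zeta|\leq C|V_m(\xi)-V_m(\zeta)|\,(|\xi|+|\zeta|)^{1-m/2},
\]
and H\"older's inequality gives
\[
\|\xi-\zeta\|_m\leq C\|V_m(\xi)-V_m(\zeta)\|_2\,(\|\xi\|_m+\|\zeta\|_m)^{1-m/2}.
\]
This proves \eqref{eq:norms}. The estimate \eqref{eq:densities} follows from
\[
\||u|^m-|v|^m\|_1\leq\|V_m(u)-V_m(v)\|_2\,\big(\|u\|_m^{m/2}+\|v\|_m^{m/2}\big),\qquad m=q,r .
\]
If $p,q\geq2$, we apply \eqref{eq:GNS} to $u-v$ and use \eqref{eq:norms}. Since $\deGNS[u]\leq1$, we get
\[
\|u-v\|_r\leq C\,\deGNS[u]^{\frac\theta p+\frac{1-\theta}q}\,\|u\|_r ,
\]
which is \eqref{eq:Lr}. \qed

\section{Proof of Theorem \ref{optimal}}
We test the estimates on two families of functions, of the same kind as those used for the Sobolev inequality in \cite{FZ}. Their deficits are controlled by the upper bound in Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{optimal}]
\emph{$\bullet$ Step 1: No exponent in \eqref{eq:norms} or \eqref{eq:densities} can be smaller than $2$.} Let $w(x)=\zeta(|x|)x_1x_2$, where $\zeta\in C_0^\infty(0,R)$ is nonnegative and nonzero, and let $u_t=Q+tw$ for small $t>0$. On the support of $w$, both $Q$ and $|\na Q|$ are bounded below. Hence $u_t\geq0$ and $\deGNS[u_t]\leq Cd(u_t,Q)\leq Ct^2$.

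For a function $h$, write $h^\sharp(x)=h(x)-h(-x_1,x_2,\dots,x_n)$. Every $v\in\cM$ is a monotone function of the distance to a point. So none of $v^\sharp$, $(|v|^q)^\sharp$, $(|v|^r)^\sharp$ changes sign in $\{x_1>0\}$. In contrast, $u_t^\sharp$, $(u_t^q)^\sharp$ and $(u_t^r)^\sharp$ are at least $ct$ on one fixed ball in this half space, and at most $-ct$ on another. Let $B_L$ contain these two balls. Then the functions
\[
(u_t-v)^\sharp,\qquad(u_t^q-|v|^q)^\sharp,\qquad(u_t^r-|v|^r)^\sharp
\]
have norm at least $ct$ in $L^1(B_L)$, for every $v\in\cM$. Now $\|h^\sharp\|_{L^1(B_L)}$ is bounded by a multiple of each of $\|h\|_1$, $\|h\|_q$ and $\|\na h\|_p$. Thus all four distances in \eqref{eq:norms} and \eqref{eq:densities} are at least $ct$. Letting $t\to0$ proves the assertion.

\medskip
\emph{$\bullet$ Step 2: The remaining exponents.} For small $t>0$, let $w_t$ be a multiple of a dilate of a fixed nonzero function in $C_0^\infty(\R^n)$, chosen so that $\|\na w_t\|_p^p=\|w_t\|_q^q=t$. Then $\|w_t\|_r=ct^{\beta/r}$. Let $u=Q+w_t(\cdot-z)$. For $|z|$ large, depending on $t$, we have $\deGNS[u]\leq Cd(u,Q)\leq Ct$.

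Let $\|\cdot\|$ be any one of $\|\na\cdot\|_p$, $\|\cdot\|_q$ and $\|\cdot\|_r$. The set
\[
\mathcal K=\{v\in\cM:\|v-Q\|\leq\|Q\|/2\}
\]
is compact for this norm. Indeed, along a bounded sequence in $\cM$ whose parameters $(\lambda,x_0)$ leave every compact subset of $(0,\infty)\times\R^n$, the functions (or their gradients, for the first norm) tend to $0$ locally in measure, and then $\liminf\|v-Q\|\geq\|Q\|$ by Fatou's lemma.

Fix $t$ with $\|w_t\|\leq\|Q\|/4$. If $v\in\cM\setminus\mathcal K$, then $\|u-v\|\geq\|Q\|/4\geq\|w_t\|$. If $v\in\mathcal K$, then the norm of $v-Q$ on the support of $w_t(\cdot-z)$ tends to $0$ as $|z|\to\infty$, uniformly in $v$. So for $|z|$ large,
\[
\inf_{v\in\cM}\|u-v\|\geq\tfrac12\|w_t\| .
\]
The three distances from $u$ to $\cM$ are therefore at least $ct^{1/p}$, $ct^{1/q}$ and $ct^{\beta/r}$, while the deficit is at most $Ct$. Letting $t\to0$, we see that the corresponding exponents cannot be smaller than $p$, $q$ and $r/\beta=pq/(\theta q+(1-\theta)p)$. Together with Step 1, this proves the theorem.
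\end{proof}

\end{document}
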